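# Urn births: the complexity of the Gaussian NPMLE and of kernel mode finding in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the worst-case cost of computing the nonparametric maximum likelihood estimator (NPMLE) of a Gaussian location mixture from $n$ points in $\mathbb R^d$. Existing guarantees are exponential in $d$. We give a randomized birth/death algorithm that brings the average log-likelihood within $\varepsilon$ of its maximum in time
$$\mathrm{poly}(n,d,1/\varepsilon)\cdot(\log n)^{O(\min\{d,\log n\})}.$$
The second factor is $n^{O(\log\log n)}$ in every dimension. New atoms are proposed by a self-reinforced urn, whose success probability is controlled by an entropy bound. Under the randomized Exponential Time Hypothesis, we prove that $n^{\Omega(\log\log n)}$ time is necessary, already for $\varepsilon=\exp(-(\log n)^\gamma)$ with any fixed $\gamma\in(0,1)$. At inverse-polynomial accuracy the complexity is therefore $n^{\Theta(\log\log n)}$. The same bounds hold for finding the mode of a Gaussian kernel density estimate, which answers a question of Luo, Musco and Widdershoven.

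## 1. Introduction

The NPMLE of Kiefer and Wolfowitz (1956) fits a mixture without fixing the number of components. For Gaussian mixtures it is a basic tool of empirical Bayes denoising (Jiang and Zhang, 2009; Saha and Guntuboyina, 2020; Soloff et al., 2025). The same program computes the rate–distortion function of an empirical distribution (Rose, 1994).

This paper concerns the cost of solving that program. An error of $1/n$ in the average log-likelihood is a constant factor in the likelihood, so inverse-polynomial accuracy is the natural target.

**From convexity to the curse of dimensionality.** The likelihood is concave in the mixing measure, but that measure lives on $\mathbb R^d$, and grids have size exponential in $d$. Methods that add one atom at a time must locate a mode of a sum of Gaussian kernels, a problem whose complexity was itself open. Lee et al. (2021) gave a quasi-polynomial algorithm for constant accuracy. Luo et al. (2023) proved NP-hardness for the box kernel and asked for a hardness result for the Gaussian kernel.

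We show that, under the randomized Exponential Time Hypothesis, both problems are neither polynomial nor NP-hard at accuracy $1/n$, and we find their complexity.

**Random births.** Our starting point is the Spawn&Prune method of De Castro, Gadat and Marteau (2026) for the Beurling LASSO. It draws random locations and gives a small mass to those that violate the first order optimality condition. Its analysis needs a lower bound on the probability of hitting the violated region. Proposals there are uniform, and a violation of size $v$ is hit with probability of order $v^d$.

We keep this architecture and let the dual certificate itself generate the proposals.

- **Urn.** Data points are drawn one at a time, each from the posterior distribution at the average of the previous draws. With probability $n^{-O(\log\log n)}$, the final average is close to a global maximizer of the certificate.
- **Refinement.** Near that maximizer, the mean-shift map contracts in all but $O(\log n)$ directions. The remaining directions are handled by polynomial optimization.
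- **Birth.** A proposal that violates the optimality condition receives a fixed small mass.
- **Death.** At the end, all but $n+1$ atoms are removed.

### 1.1 Nonparametric maximum likelihood and mode finding

Let $n\ge3$ and $x_1,\dots,x_n\in\mathbb Q^d$. Put $\varphi(x,\theta)=e^{-|x-\theta|^2/2}$. For a probability measure $G$ on $\mathbb R^d$, let $f_G(x)=\int\varphi(x,\theta)\,dG(\theta)$. The NPMLE problem is
$$\ell^\star=\sup_G\ell(G),\qquad \ell(G)=\frac1n\sum_{i=1}^n\log f_G(x_i).\tag{$\mathcal P$}$$
Solving it to accuracy $\varepsilon\in(0,1)$ means returning a finitely supported $G$ with $\ell(G)\ge\ell^\star-\varepsilon$.

Given also positive rational weights $w_i$, the mode finding problem is
$$g^\star=\max_{\theta\in\mathbb R^d}g(\theta),\qquad g(\theta)=\sum_{i=1}^nw_i\,\varphi(x_i,\theta).\tag{$\mathcal M$}$$
Solving it to accuracy $\varepsilon$ means returning $\theta$ with $g(\theta)\ge(1-\varepsilon)g^\star$.

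Time is counted in bit operations, and $b\ge nd$ denotes the length of the input. We make no assumption on the data.

### 1.2 First order optimality condition

The *dual certificate* of $G$ is
$$D_G(\theta)=\frac1n\sum_{i=1}^n\frac{\varphi(x_i,\theta)}{f_G(x_i)}.$$
It has the form of the function $g$ in $(\mathcal M)$. The following facts are classical in substance (Lindsay, 1983), and Appendix A proves them.

**Proposition 1.1.** *Let $G$ be a probability measure.*

1. *We have $\ell^\star-\ell(G)\le\log\max_\theta D_G(\theta)$.*
2. *If $D_G(\theta)\ge1+v$ with $0<v\le1$, and $s=v/(8n)$, then*
$$\ell\big((1-s)G+s\delta_\theta\big)\ge\ell(G)+\frac{v^2}{16n}.$$

Thus either $G$ is nearly optimal, or there is a region in which any birth makes progress.

### 1.3 The birth/death algorithm

**Algorithm 1.** Start from $G=\frac1n\sum_i\delta_{x_i}$ and set $s=\varepsilon/(32n)$.

1. Compute rational weights $w_i$ equal to $1/(nf_G(x_i))$ up to relative error $\varepsilon/16$.
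2. *Proposals.* Run the urn (Section 2.2) and the refinement (Section 2.3) repeatedly, so as to solve $(\mathcal M)$ to accuracy $\varepsilon/16$. Let $\theta$ be the best proposal.
3. *Birth.* Evaluate $D_G(\theta)$ to within $\varepsilon/16$. If the computed value is at least $1+5\varepsilon/16$, replace $G$ by $(1-s)G+s\delta_\theta$ and return to step 1.
4. *Death.* Otherwise, reduce $G$ to at most $n+1$ atoms by Carathéodory elimination (Appendix B.4) and stop.

### 1.4 Complexity results

Write $d_*=\min\{d,\log n\}$. Theorem 2.4 solves $(\mathcal M)$ in time $b^{O(1)}(\log(n/\varepsilon))^{O(d_*)}$. Theorem 2.5 solves $(\mathcal P)$ in time $(b/\varepsilon)^{O(1)}(\log n)^{O(d_*)}$. Theorem 3.2 gives the lower bound $n^{\Omega(\log\log n)}$ for both problems. These bounds match, up to the constant in the exponent, whenever
$$n^{-O(1)}\le\varepsilon\le\exp(-(\log n)^\gamma).$$

### 1.5 Related works

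**Computing the NPMLE.** The standard method restricts $G$ to a grid (Koenker and Mizera, 2014; Soloff et al., 2025). Polyanskiy and Sellke (2025) give certified algorithms for $d=1$. Gupta and Mukherjee (2026) treat general $d$ and, for almost every dataset in a suitable regime, obtain time $O(n\varepsilon^{-1}\log^{d+2}(1/\varepsilon))$.

Yan et al. (2024) move the atoms by Wasserstein–Fisher–Rao descent. Wang et al. (2026) prove convergence and global optimality of this descent through a Łojasiewicz inequality, which does not by itself give a worst-case running time. When the number of components is prescribed, maximum likelihood is NP-hard (Tosh and Dasgupta, 2018).

**Mode finding.** For constant $\varepsilon$, Lee et al. (2021) obtain time $n(\log n)^{O(d)}$ by solving polynomial systems, and time $O(nd)+(\log n)^{O(\log^3n)}$ after a random projection. The dimension of the projection grows polynomially in $1/\varepsilon$. Luo et al. (2023) extend this approach to other kernels. To our knowledge, no subexponential algorithm was known for $(\mathcal P)$ or $(\mathcal M)$ at accuracy $1/n$ in unrestricted dimension, and no superpolynomial lower bound was known.

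**Origin of the tools.** Random births with a bound on their success probability come from De Castro et al. (2026). The update in step 3 is the classical vertex direction step. Approximating a mean by a short sample average goes back to Maurey, and to Inaba et al. (1994) in clustering. Our entropy argument is in the spirit of Barak et al. (2011) and Eldan (2020).

The refinement combines mean shift (Fukunaga and Hostetler, 1975), a Lyapunov–Schmidt reduction, and the use of polynomial systems by Lee et al. (2021). The grouping of vertices in the lower bound follows Lokshtanov et al. (2018). The new steps are the urn bound, the reduction to $O(\log n)$ variables at every accuracy, and the hard instances.

### 1.6 Notation

Logarithms are natural and $L=\log n>1$. We write $|\cdot|$ for the Euclidean or Hermitian norm, $\|\cdot\|$ for the operator norm, and $\langle u,v\rangle=\sum_ju_jv_j$, without conjugation. The letter $C$ denotes absolute constants.

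## 2. Birth process

In $(\mathcal M)$ we normalize $\max_iw_i=1$. Then $1\le g^\star\le n$, and $g$ is $n$-Lipschitz. Define the posterior distribution and the mean-shift map by
$$\pi_\theta(i)=\frac{w_i\varphi(x_i,\theta)}{g(\theta)},\qquad m(\theta)=\sum_i\pi_\theta(i)\,x_i .$$
The Jacobian $Dm(\theta)$ is the covariance matrix of the data under $\pi_\theta$.

### 2.1 The posterior at a global mode

Fix a global maximizer $\theta^\star$ of $g$, and set
$$p=\pi_{\theta^\star},\qquad \xi_i=x_i-\theta^\star,\qquad Z(\delta)=\sum_ip_ie^{\langle\delta,\xi_i\rangle},\qquad S=\sum_ip_i\,\xi_i\xi_i^\top .$$
Expanding the square in $\varphi$ gives
$$g(\theta^\star+\delta)=g^\star e^{-\langle\delta,\delta\rangle/2}Z(\delta),\qquad \pi_{\theta^\star+\delta}(i)=\frac{p_ie^{\langle\delta,\xi_i\rangle}}{Z(\delta)}.\tag{1}$$

**Lemma 2.1.** *For every $\delta\in\mathbb R^d$, we have $Z(\delta)\le e^{|\delta|^2/2}$. Moreover,*
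$$\sum_ip_i\xi_i=0,\qquad S\preceq I,\qquad p_i\le e^{-|\xi_i|^2/2},\qquad \operatorname{tr}S\le2d_* .$$

The trace bound is the reason why the dimension disappears.

### 2.2 The urn

Draw $I_1$ uniformly from $\{1,\dots,n\}$. For $t\ge1$, set
$$\theta_t=\frac1t\sum_{j\le t}x_{I_j}\qquad\text{and draw}\qquad I_{t+1}\sim\pi_{\theta_t}.$$

**Proposition 2.2 (success probability of a proposal).** *For every $K\ge1$,*
$$\mathbb P\Big(|\theta_K-\theta^\star|^2\le\frac{4d_*}{K}\Big)\ \ge\ \frac1{4n^2}\,(eK)^{-2d_*}.$$

The proof is in Appendix B.1. An average of $K$ independent draws from the unknown distribution $p$ would be close to $\theta^\star$, but guessing these draws blindly costs $n^K$. In the urn, the guesses improve as the average converges. Draw number $t+1$ costs at most $d_*/t$ in relative entropy, and the sum of these costs is logarithmic in $K$.

### 2.3 Refinement

The urn alone would cost $n^{O(\log n)}$ at accuracy $1/n$. We therefore stop it after $O(L^5)$ draws and finish deterministically.

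Let $c_1$ be the absolute constant of Lemma A.1. Set
$$\rho=c_1L^{-3/2},\qquad r=\min\{d,\lceil32L\rceil\},$$
and let $a$ be a rational number in $[\rho/(32\sqrt r),\,\rho/(16\sqrt r)]$.

Given a point $\theta_0$, compute a rational $d\times r$ matrix $B$ with $\|Dm(\theta_0)-BB^\top\|\le1/4$. For $u\in[-a,a]^r$, let $T(u)$ be the limit of the iteration of
$$\Gamma_u(\theta)=m(\theta)-BB^\top(\theta-\theta_0)+Bu,\tag{2}$$
started at $\theta_0$. The refinement interpolates $g\circ T$ by a polynomial, maximizes that polynomial on the cube, and returns the image of the maximizer under $T$.

**Proposition 2.3.** *If $|\theta_0-\theta^\star|\le a/2$, these operations are well defined. They can be carried out in time $b^{O(1)}(\log(n/\varepsilon))^{O(d_*)}$, and return a rational point $\hat\theta$ with $g(\hat\theta)\ge(1-\varepsilon/2)g^\star$.*

The proof is in Appendix B.2.

### 2.4 Global convergence results

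**Theorem 2.4 (mode finding).** *For $\varepsilon,\beta\in(0,1)$, a randomized algorithm solves $(\mathcal M)$ to accuracy $\varepsilon$, with probability at least $1-\beta$, in time*
$$b^{O(1)}\big(\log(n/\varepsilon)\big)^{O(d_*)}\log(2/\beta).$$

**Theorem 2.5 (NPMLE).** *With probability at least $2/3$, Algorithm 1 returns a measure $G$ with at most $n+1$ atoms and $\ell(G)\ge\ell^\star-\varepsilon$. Its running time is*
$$(b/\varepsilon)^{O(1)}(\log n)^{O(d_*)}\ \le\ (b/\varepsilon)^{O(1)}\,n^{O(\log\log n)}.$$

The proofs are in Appendices B.3 and B.4.

**Remark 2.6.** Algorithm 1 runs in polynomial time when $d=O(\log n/\log\log n)$. Theorem 2.4 stays quasi-polynomial even for $\varepsilon=2^{-\mathrm{poly}(b)}$. Gaussian mode finding is therefore not NP-hard at any such accuracy, unless NP has randomized quasi-polynomial algorithms. This separates the Gaussian kernel from the box kernel.

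## 3. A matching lower bound

### 3.1 Assumption

**Assumption $(\mathcal H_{\rm ETH})$.** There is $c_0>0$ such that no bounded-error randomized algorithm decides 3-colourability of $N$-vertex graphs in time $O(2^{c_0N})$.

This follows from the randomized Exponential Time Hypothesis (Dell et al., 2014), by the sparsification lemma and reductions of Impagliazzo et al. (2001).

### 3.2 Hard samples

Put $e_\theta(x)=e^{\langle\theta,x\rangle-|\theta|^2/2}$. The certificate of the single Gaussian $G=\delta_0$ is
$$D_{\delta_0}(\theta)=\frac1n\sum_ie_\theta(x_i).$$
Under an exactly Gaussian law, its expectation is identically $1$. We perturb that law so that the certificate exceeds $1$ noticeably exactly when a given graph is 3-colourable. Each coordinate of $\theta$ encodes the colours of about $\log N$ vertices, while the sample size is only exponential in the number of coordinates.

**Proposition 3.1.** *Fix $\gamma\in(0,1)$. Given a graph with $N$ vertices, one can compute an integer $d=\Theta(N/(\gamma\log N))$ and a rational $\eta\in(0,1)$ with $\log(1/\eta)=o(d^\gamma)$. In time $2^{O(d)}$ one can then sample $n=2^{30d}$ rational points, of norm at most $4\sqrt d$ and with $O(d)$ bits per coordinate. For large $N$, the following holds with probability at least $0.98$.*

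1. *If the graph is not 3-colourable, then $\max_\theta D_{\delta_0}(\theta)\le1+3e^{-d}$.*
2. *If it is 3-colourable, some $\bar\theta$ satisfies*
$$D_{\delta_0}(\bar\theta)\ge1+\eta,\qquad \frac1n\sum_i\big(e_{\bar\theta}(x_i)-1\big)^2\le C_*,$$
*where $C_*\ge1$ is an absolute constant.*

### 3.3 Hardness results

**Theorem 3.2.** *Assume $(\mathcal H_{\rm ETH})$. For every $\gamma\in(0,1)$ there is $c_\gamma>0$ such that no randomized algorithm solves $(\mathcal P)$ to accuracy $\exp(-(\log n)^\gamma)$, with probability $2/3$, in time $O(n^{c_\gamma\log\log n})$. The same is true of $(\mathcal M)$ with unit weights. Both statements hold for inputs with $d\le\log n$ and $O(\log n)$ bits per coordinate.*

Both results are proved in Appendix C. Together with Theorems 2.4 and 2.5, they give the following.

**Corollary 3.3.** *Assume $(\mathcal H_{\rm ETH})$ and fix $c>0$. On inputs of length $n^{O(1)}$, the randomized complexity of $(\mathcal P)$ and of $(\mathcal M)$ at accuracy $n^{-c}$ is $n^{\Theta(\log\log n)}$. Neither problem has a fully polynomial randomized approximation scheme.*

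**Remark 3.4 (scope).** For constant $\varepsilon$ the upper bounds still apply, but we do not know whether polynomial time is possible. The proofs use that all components have the same known covariance. The constants in the exponents are large, and we make no claim about practical performance.

## Appendix A. Technical lemmas

### A.1 Proof of Proposition 1.1

For any $G'$, Jensen's inequality gives
$$\ell(G')-\ell(G)\le\log\Big(\frac1n\sum_i\frac{f_{G'}(x_i)}{f_G(x_i)}\Big)=\log\int D_G\,dG'.$$
This proves item 1.

Since $\log(1+z)\ge z-z^2$ for $z\ge-1/2$, any numbers $z_i\ge0$ and any $s\in[0,1/2]$ satisfy
$$\frac1n\sum_i\log\big(1+s(z_i-1)\big)\ge s\Big(\frac1n\sum_iz_i-1\Big)-\frac{s^2}n\sum_i(z_i-1)^2.\tag{3}$$
With $z_i=\varphi(x_i,\theta)/f_G(x_i)$, the left side is the gain from a birth of mass $s$ at $\theta$.

Replace each $z_i$ by $\min\{z_i,2n\}$, which can only decrease the left side. The new average $\bar z$ is at least $1+v$, because either nothing was truncated or $\bar z\ge2$. Also
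$$\frac1n\sum_i(z_i-1)^2\le2n\bar z-2\bar z+1\le2n\bar z.$$
The gain is therefore at least
$$s\big[(1-2ns)\bar z-1\big]\ge s\big[(1-v/4)(1+v)-1\big]\ge sv/2.\qquad∎$$

### A.2 Proof of Lemma 2.1

The bound on $Z$ follows from (1) and $g\le g^\star$. Expanding it at $\delta=0$ gives $\sum_ip_i\xi_i=0$ and $S\preceq I$, so $\operatorname{tr}S\le d$.

Taking $\delta=\xi_i$ gives $p_ie^{|\xi_i|^2}\le Z(\xi_i)\le e^{|\xi_i|^2/2}$, which is the bound on $p_i$. Consequently
$$\operatorname{tr}S=\sum_ip_i|\xi_i|^2\le2\sum_ip_i\log(1/p_i)\le2\log n.\qquad∎$$

### A.3 A complex neighbourhood of the mode

**Lemma A.1.** *There is an absolute constant $c_1\in(0,1/2]$ with the following property. Let $\rho=c_1L^{-3/2}$ and $\mathcal B=\{\theta\in\mathbb C^d:|\theta-\theta^\star|\le\rho\}$. Then $g$ and $m$ extend holomorphically to a neighbourhood of $\mathcal B$, and on $\mathcal B$,*
$$|g|\le2g^\star,\qquad\|Dm-S\|\le1/16.$$

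*Proof.* We claim that there is an absolute constant $C_0\ge1$ such that
$$\sum_ip_i|\xi_i|^je^{|\xi_i|/\sqrt L}\le C_0L^{j/2}\qquad(j=0,1,2,3).$$
The indices with $|\xi_i|\le4\sqrt L$ contribute at most $4^je^4L^{j/2}$. For every other index, Lemma 2.1 gives $p_i\le n^{-4}e^{-|\xi_i|^2/4}$. The function $t^je^{t-t^2/4}$ is bounded on $[0,\infty)$, so the claim follows.

Hence, for complex $|\delta|\le L^{-1/2}$, the $j$-th derivative of $Z$ has norm at most $C_0L^{j/2}$ as a multilinear form. If $c_1\le1/(2C_0)$, then $|Z(\delta)-1|\le1/2$ for $|\delta|\le\rho$. On that ball $\log Z$ is holomorphic, and its third derivative has norm at most
$$(2C_0+12C_0^2+16C_0^3)\,L^{3/2}.$$

By (1), $m(\theta^\star+\delta)=\theta^\star+\nabla\log Z(\delta)$, and $\nabla^2\log Z(0)=S$. Taking $c_1$ small enough gives the bound on $Dm$. Finally, (1) gives $|g|\le\frac32e^{\rho^2/2}g^\star\le2g^\star$. ∎

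### A.4 Two cited results

**(T1)** (Renegar, 1992, Theorem 1.1.) Consider $\sigma$ polynomial inequalities of degree at most $M\ge2$ in $r$ variables, with integer coefficients of at most $\tau$ bits. Whether they have a common real solution can be decided in $(\sigma M)^{O(r)}\tau^{O(1)}$ bit operations.

**(T2)** (Rivlin, 1974.) Polynomial interpolation at the $M+1$ Chebyshev nodes of an interval has norm at most $1+\frac2\pi\log(M+1)\le M+1$, as an operator for the supremum norm.

## Appendix B. Proofs of the upper bounds

### B.1 Proof of Proposition 2.2

Let $\mathbb P$ be the law of $(I_1,\dots,I_K)$ under the urn, and let $\mathbb Q=p^{\otimes K}$. Put $\delta_t=\theta_t-\theta^\star$.

Under $\mathbb Q$, the vector $\delta_t$ is an average of $t$ independent centred vectors with covariance $S$. Thus
$$\mathbb E_{\mathbb Q}|\delta_t|^2=\frac{\operatorname{tr}S}t\le\frac{2d_*}t.\tag{4}$$
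By (1) and Lemma 2.1,
$$\mathrm{KL}(p\,\|\,\pi_{\theta^\star+\delta})=\log Z(\delta)-\Big\langle\delta,\sum_ip_i\xi_i\Big\rangle=\log Z(\delta)\le\frac{|\delta|^2}2 .$$
The relative entropy of $p$ with respect to the uniform law is at most $\log n$. The chain rule and (4) therefore give
$$\mathrm{KL}(\mathbb Q\,\|\,\mathbb P)\le\log n+\sum_{t=1}^{K-1}\frac{d_*}t\le\log n+d_*\log(eK).$$

Let $A=\{|\delta_K|^2\le4d_*/K\}$. By (4) and Markov's inequality, $\mathbb Q(A)\ge1/2$. Data processing with respect to the partition $\{A,A^c\}$ yields
$$\mathrm{KL}(\mathbb Q\,\|\,\mathbb P)\ge\mathbb Q(A)\log\frac1{\mathbb P(A)}-\log2\ge\frac12\log\frac1{\mathbb P(A)}-\log2 .$$
Combining the two bounds proves the claim. ∎

### B.2 Proof of Proposition 2.3

**Step 1: the matrix $B$.** The matrix $S_0=Dm(\theta_0)$ is positive semidefinite, and $\|S_0-S\|\le1/16$ by Lemma A.1. If $r<d$, then $r\ge32L$. By Weyl's inequality and Lemma 2.1, the $(r+1)$-th largest eigenvalue of $S_0$ is then at most
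$$\frac{2L}{r+1}+\frac1{16}\le\frac18 .$$
So the truncated eigendecomposition of $S_0$ has error at most $1/8$. Computing it approximately, in polynomial time, gives a rational $B$ with $\|S_0-BB^\top\|\le1/4$.

Since $\|S\|\le1$, we have $\|B\|\le2$. On $\mathcal B$ we also have
$$\|Dm-BB^\top\|\le\frac1{16}+\frac1{16}+\frac14\le\frac12.\tag{5}$$

**Step 2: reduction to $r$ variables.** Put $u^\star=B^\top(\theta^\star-\theta_0)$. Then $|u^\star|\le a$, so $u^\star\in[-a,a]^r$. Since $m(\theta^\star)=\theta^\star$, definition (2) gives
$$\Gamma_u(\theta^\star)=\theta^\star+B(u-u^\star).$$

Let $\mathcal U=\{u\in\mathbb C^r:|u-u^\star|<\rho/5\}$. For $u\in\mathcal U$, inequality (5) shows that $\Gamma_u$ is $\frac12$-Lipschitz on $\mathcal B$. For $\theta\in\mathcal B$,
$$|\Gamma_u(\theta)-\theta^\star|\le\frac\rho2+\frac{2\rho}5<\rho.$$
Hence $\Gamma_u$ is a contraction of $\mathcal B$.

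The iterates started at $\theta_0$ are holomorphic in $u$ and converge uniformly on $\mathcal U$. Their limit $T(u)$ is therefore holomorphic. It is $4$-Lipschitz, it is real for real $u$, and $T(u^\star)=\theta^\star$. Consequently $F=g\circ T$ is holomorphic on $\mathcal U$, with
$$|F|\le2g^\star,\qquad F(u^\star)=g^\star.$$

For real $u$, the point $T(u)$ can be computed to $\tau$ bits in time polynomial in $b$ and $\tau$. Indeed, rounding errors are damped by the contraction, and the margin $\rho/10$ keeps the rounded iterates in $\mathcal B$. The probabilities $\pi_\theta(i)$ are evaluated after factoring out the largest exponential.

**Step 3: polynomial approximation.** Let $u\in[-a,a]^r$, and let $z\in\mathbb C$ with $|z|\le2$. Then
$$|zu-u^\star|\le3a\sqrt r\le3\rho/16<\rho/5.$$
By Cauchy's estimate, the $j$-th Taylor coefficient of $z\mapsto F(zu)$ has modulus at most $2^{1-j}g^\star$. Thus the Taylor polynomial of $F$ at $0$, of total degree $M$, approximates $F$ on the cube to within $2^{1-M}g^\star$.

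Interpolation on the tensor Chebyshev grid with $(M+1)^r$ nodes reproduces that polynomial. By (T2) it has norm at most $(M+1)^r$. The interpolant of $F$ therefore has error at most
$$4(M+1)^r\,2^{-M}g^\star.$$
This is at most $\varepsilon g^\star/16$ for $M=\lceil C(r\log(2r)+\log(1/\varepsilon))\rceil$.

Compute the nodes, the values of $F$ and the coefficients of the interpolant to $(rM\log n)^{O(1)}$ bits. This gives a rational polynomial $P$, of total degree at most $rM$, such that
$$|P-F|\le\varepsilon g^\star/8\quad\text{on }[-a,a]^r.$$

**Step 4: maximization.** Apply (T1) with bisection, first on the value of $P$ and then on the coordinates of the cube. This finds a rational point $\hat u$ of the cube with $P(\hat u)\ge\max P-\varepsilon/8$. Since $g^\star\ge1$,
$$F(\hat u)\ge P(u^\star)-\frac\varepsilon8-\frac{\varepsilon g^\star}8\ge\Big(1-\frac{3\varepsilon}8\Big)g^\star .$$
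Return a rational point within $\varepsilon/(8n)$ of $T(\hat u)$. As $g$ is $n$-Lipschitz, this loses at most $\varepsilon g^\star/8$.

The total time is $b^{O(1)}(rM)^{O(r)}$. Since $r\le33d_*$ and $2^{O(r)}\le n^{O(1)}$, this is the stated bound. ∎

### B.3 Proof of Theorem 2.4

Take $K=\lceil16d_*/a^2\rceil=O(L^5)$. By Proposition 2.2, the urn satisfies $|\theta_K-\theta^\star|\le a/2$ with probability at least
$$p_0=\frac1{4n^2}(eK)^{-2d_*}=n^{-O(1)}(\log n)^{-O(d_*)}.$$
Implement each draw with total variation error at most $p_0/(2K)$. The success probability is then at least $p_0/2$.

Run $\lceil2p_0^{-1}\log(2/\beta)\rceil$ independent urns and refine each result. Abort any refinement that exceeds the time bound of Proposition 2.3. Discard any output outside the unit neighbourhood of the bounding box of the data. A successful output is not discarded, since it lies within distance $1$ of $\theta^\star=m(\theta^\star)$, which is in the convex hull of the data.

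Evaluate $g$ at the remaining outputs to within $\varepsilon/8$, and return the best. If none remains, return $x_1$. With probability at least $1-\beta$, some urn succeeds. The returned value is then at least
$$(1-\varepsilon/2)g^\star-\varepsilon/4\ge(1-\varepsilon)g^\star.\qquad∎$$

### B.4 Proof of Theorem 2.5

**Births.** A birth occurs only if $D_G(\theta)\ge1+\varepsilon/4$. By Proposition 1.1, it raises $\ell$ by at least $\varepsilon^2/(256n)$. Initially $\ell(G)\ge-\log n$, and $\ell\le0$ always. So there are at most $256\,n\log n/\varepsilon^2$ births.

Each term $\log f_G(x_i)$ is nonpositive, so $f_G(x_i)\ge n^{-n}$ throughout. The weights in step 1 therefore need only $O(n\log n+\log(1/\varepsilon))$ bits each. The atoms and masses of $G$ have length polynomial in $b/\varepsilon$.

**Stopping.** Choose $\beta$ in Theorem 2.4 so that all calls succeed with probability at least $2/3$. On that event, every chosen $\theta$ satisfies
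$$D_G(\theta)\ge\frac{(1-\varepsilon/16)^2}{1+\varepsilon/16}\max D_G\ge(1-\varepsilon/4)\max D_G .$$
When the births stop, $D_G(\theta)\le1+3\varepsilon/8$. Proposition 1.1 then gives
$$\ell^\star-\ell(G)\le\log\frac{1+3\varepsilon/8}{1-\varepsilon/4}\le\frac{3\varepsilon}4 .$$

**Death.** Write $G=\sum_j\omega_j\delta_{\vartheta_j}$. Choose rationals $\tilde\varphi_{ij}$ within $\varepsilon n^{-n}/16$ of $\varphi(x_i,\vartheta_j)$. In polynomial time, find a basic solution of
$$\omega'\ge0,\qquad\sum_j\omega'_j=1,\qquad\sum_j\omega'_j\tilde\varphi_{ij}=\sum_j\omega_j\tilde\varphi_{ij}\quad(1\le i\le n).$$
It has at most $n+1$ nonzero entries. The corresponding measure $G'$ satisfies $f_{G'}(x_i)\ge(1-\varepsilon/8)f_G(x_i)$ for all $i$. Hence $\ell(G')\ge\ell(G)-\varepsilon/4$.

**Time.** The inequality $x^y\le y^ye^x$ gives $(\log(1/\varepsilon))^{Cd_*}\le(Cd_*)^{Cd_*}/\varepsilon$. Since $d_*\le\log n$, each call to Theorem 2.4 costs $(b/\varepsilon)^{O(1)}(\log n)^{O(d_*)}$. The number of calls is polynomial in $n/\varepsilon$. ∎

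## Appendix C. Proofs of the lower bounds

### C.1 Proof of Proposition 3.1

**Step 1: grouping.** Let $z=\lceil(\gamma/4)\log_3N\rceil$. After adding isolated vertices, split the graph into $k=\lceil N/z\rceil$ blocks of $z$ vertices. Index the colourings of a block by $\alpha\in\{1,\dots,q\}$, where $q=3^z\le3N^{\gamma/4}$. Set $d=k+1$ and write $\theta=(\theta^0,\dots,\theta^k)$.

Let $\mathcal F$ be the set of pairs $((j,\alpha),(j',\alpha'))$ of the following two kinds:

- $j<j'$, and the colourings $\alpha,\alpha'$ make some edge between blocks $j$ and $j'$ monochromatic;
- $(j,\alpha)=(j',\alpha')$, and $\alpha$ is improper inside block $j$.

A tuple $(\alpha_1,\dots,\alpha_k)$ is a proper colouring exactly when it contains no pair of $\mathcal F$. Also $|\mathcal F|\le k^2q^2$.

**Step 2: a trigonometric polynomial.** Put $y_\alpha=\alpha/(qk)$ and
$$\lambda_\alpha(t)=\prod_{\alpha'\ne\alpha}\frac{\sin t-y_{\alpha'}}{y_\alpha-y_{\alpha'}} .$$
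These are the Lagrange basis polynomials in the variable $\sin t$, so $\sum_\alpha\lambda_\alpha\equiv1$. Define
$$Q(\theta)=(1-\cos\theta^0)\Big(1-q^4\sum_{((j,\alpha),(j',\alpha'))\in\mathcal F}\lambda_\alpha(\theta^j)^2\,\lambda_{\alpha'}(\theta^{j'})^2\Big).$$
Then $Q(0)=0$.

Suppose the graph is not 3-colourable. For any $\theta$ and each $j$, choose $\alpha_j$ with $|\lambda_{\alpha_j}(\theta^j)|\ge1/q$. This tuple contains a pair of $\mathcal F$, so the sum is at least $q^{-4}$. Hence $Q\le0$ everywhere.

Suppose instead that $(\alpha_j)$ is a proper colouring. Take $\bar\theta^0=\pi$ and $\bar\theta^j=\arcsin y_{\alpha_j}$. The sum vanishes at $\bar\theta$, so $Q(\bar\theta)=2$. For $k\ge3$,
$$|\bar\theta|^2\le\pi^2+\frac{\pi^2}{4k}\le11.$$

**Step 3: a perturbed Gaussian.** Write $Q(\theta)=\sum_\omega c_\omega e^{\mathrm i\langle\omega,\theta\rangle}$. This sum has $N^{O(1)}$ terms, and each has $|\omega|^2\le1+16q^2$.

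The sum of the moduli of the Fourier coefficients is a submultiplicative norm. For $\lambda_\alpha$ it is at most $(2qk)^q$. Hence
$$\sum_\omega|c_\omega|\le4k^2q^6(2qk)^{4q}.$$
Define
$$h(x)=\sum_\omega c_\omega e^{|\omega|^2/2}e^{\mathrm i\langle\omega,x\rangle},\qquad\frac1\eta=4k^2q^6(2qk)^{4q}\,3^{8q^2+1}.$$
Then $h$ is real and $|\eta h|\le1$. Moreover,
$$\log(1/\eta)=O(q^2+q\log k)=O(N^{\gamma/2})=o(d^\gamma).$$

Let $W$ be a standard Gaussian vector in $\mathbb R^d$, with density $\psi$. By construction, $\mathbb Eh(\theta+W)=Q(\theta)$. Set $\mu=(1+\eta h)\psi$, so that $0\le\mu\le2\psi$. Since $e_\theta(x)\psi(x)=\psi(x-\theta)$,
$$\int e_\theta\,\mu=1+\eta Q(\theta).\tag{6}$$
Taking $\theta=0$ shows that $\mu$ is a probability density.

**Step 4: truncation.** Let $R=4\sqrt d$, and let $X$ have law $\mu$ conditioned on $|X|\le R$. For $|\theta|\le\sqrt d$, Gaussian concentration gives
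$$\mathbb P(|\theta+W|>R)\le\mathbb P(|W|>3\sqrt d)\le e^{-2d}.$$
In particular the ball has $\mu$-mass at least $1-2e^{-2d}$. For large $d$, equation (6) now yields the following.

- In the non-colourable case, $\mathbb Ee_\theta(X)\le(1-2e^{-2d})^{-1}\le1+e^{-d}$ for all $\theta$.
- In the colourable case, $\mathbb Ee_{\bar\theta}(X)\ge1+2\eta-2e^{-2d}\ge1+2\eta-e^{-d}$. Also $\mathbb Ee_{\bar\theta}(X)^2\le3e^{|\bar\theta|^2}\le3e^{11}$.

**Step 5: sampling.** Let $X_1,\dots,X_n$ be independent copies of $X$, with $n=2^{30d}\ge e^{20d}$. For $|x|\le R$, the function
$$\theta\mapsto e_\theta(x)=e^{|x|^2/2}\varphi(x,\theta)$$
takes values in $[0,e^{8d}]$ and is $e^{8d}$-Lipschitz. It is at most $1$ when $|\theta|\ge2R$, so only the ball $|\theta|\le2R$ needs attention.

Cover that ball by a net of mesh $e^{-9d}/4$ with $e^{O(d^2)}$ points. At each net point, Hoeffding's inequality bounds the probability of a deviation larger than $e^{-d}/2$ by $2\exp(-e^{2d}/2)$. Therefore, with probability $1-o(1)$,
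$$\sup_{|\theta|\le2R}\Big|\frac1n\sum_ie_\theta(X_i)-\mathbb Ee_\theta(X)\Big|\le e^{-d}.$$
In the colourable case, Markov's inequality also gives $\frac1n\sum_ie_{\bar\theta}(X_i)^2\le300e^{11}$ with probability at least $0.99$.

**Step 6: rounding.** The law of $X$ is sampled by rejection. Draw $W$, reject it if $|W|>R$, and otherwise accept it with probability $(1+\eta h(W))/2$. Each trial succeeds with probability at least $1/3$.

Run this with $N^{O(1)}$ bits of precision and $N^{O(1)}$ trials per point, and round the results inward. We obtain rational points $x_i$ in the ball, with $O(d)$ bits per coordinate. They can be coupled with the $X_i$ so that, with probability $1-o(1)$, all $|x_i-X_i|\le e^{-20d}$. For $|\theta|\le2R$, this changes each value $e_\theta(X_i)$ by at most
$$2R\,e^{8d}e^{-20d}\le e^{-d}.$$

Steps 4 to 6 contribute a total error of at most $3e^{-d}$. This proves item 1. Since $3e^{-d}\le\eta$ for large $N$, it also proves item 2. ∎

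### C.2 Proof of Theorem 3.2

Use the sample of Proposition 3.1, and work on the event described there. Note that $d\le\log n$.

**The NPMLE.** In the non-colourable case, Proposition 1.1 gives
$$\ell^\star-\ell(\delta_0)\le3e^{-d}.$$
In the colourable case, apply (3) with $z_i=e_{\bar\theta}(x_i)$ and $s=\eta/(2C_*)$. This gives
$$\ell^\star-\ell(\delta_0)\ge\Delta:=\frac{\eta^2}{4C_*}.$$

The accuracy satisfies $\varepsilon=\exp(-(\log n)^\gamma)\le\exp(-d^\gamma)$, while $\log(1/\Delta)=o(d^\gamma)$. For large $N$, both $\varepsilon$ and $3e^{-d}$ are therefore at most $\Delta/4$.

For any $\varepsilon$-optimal $G$, the difference $\ell(G)-\ell(\delta_0)$ is thus at least $3\Delta/4$ in the colourable case and at most $\Delta/4$ otherwise. Evaluating it to within $\Delta/8$ decides colourability. The evaluation takes time polynomial in $n$ and in the length of $G$.

**The mode.** Repeat each point $x_i$ a number $n_i$ of times, where $|n_i-e^{d+|x_i|^2/2}|\le1$. The new sample has size $n'$ with $n\le n'\le e^{31d}$. Its unit-weight kernel sum $g$ satisfies
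$$\Big|\frac{g(\theta)}{ne^d}-D_{\delta_0}(\theta)\Big|\le e^{-d}\qquad\text{for all }\theta.$$
The accuracy $\exp(-(\log n')^\gamma)$ is $o(\eta)$. At a solution of that accuracy, the ratio $g/(ne^d)$ is at least $1+\eta/2$ in the colourable case. Otherwise it is at most $1+4e^{-d}\le1+\eta/4$. Evaluating this ratio decides colourability.

**Running time.** In both reductions the sample size is at most $e^{31d}$, and $d\log d=O(N/\gamma)$. An algorithm with running time $O(n^{c\log\log n})$ on samples of size $n$ would therefore decide 3-colourability in time
$$2^{O(d)}+2^{O(cN/\gamma)}.$$
Its success probability would be at least $0.98\cdot\frac23>0.65$, which a majority vote amplifies. Since $d=o(N)$, this contradicts $(\mathcal H_{\rm ETH})$ when $c$ is a small enough multiple of $c_0\gamma$. ∎
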